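\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem*{theor}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\tEin}{\widetilde{\mathrm{Ein}}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sch}{\mathsf{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{A Ferrand--Obata theorem in every signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

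\begin{abstract}
We prove that a closed pseudo-Riemannian manifold of dimension at least three, of any signature, which has conformal transformations with arbitrarily small derivative at some point, is a quotient of the universal cover of the Einstein universe. The metric is only assumed smooth, and the conformal group may be discrete. The conclusion holds in particular in the presence of an attracting fixed point, or of a non-linearizable fixed point whose holonomy has a dominant Jordan block. This answers a question of Frances and Melnick for singularities of timelike or spacelike type.
\end{abstract}

\maketitle

\section{Introduction}

This article is about the influence that the behavior of conformal transformations near one point has on the global geometry of a closed manifold. Throughout, $(M,g)$ is a smooth, closed, connected pseudo-Riemannian manifold of signature $(p,q)$, with $p\le q$ and $n=p+q\ge 3$. Its group of conformal diffeomorphisms is $\Conf(M)$. Norms, lengths and distances refer to an auxiliary Riemannian metric.

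The basic example is the \emph{Einstein universe} $\Ein^{p,q}$, the space of null lines of $\R^{p+1,q+1}$. Its universal cover $\tEin^{p,q}$ is $\Sph^q$ if $p=0$, $\R\times\Sph^q$ if $p=1$, and $\Sph^p\times\Sph^q$ if $p\ge2$. It is a conformal compactification of the Minkowski space $\R^{p,q}$, whose homotheties extend to it. So it has conformal transformations which shrink open sets to a point. For $p=0$ this behavior characterizes the model.

\begin{theor}[Ferrand \cite{Fe}, Obata \cite{O}]
A closed Riemannian manifold with non-compact conformal group is conformally diffeomorphic to the round sphere.
\end{theor}

D'Ambra and Gromov \cite{DG} asked for a pseudo-Riemannian version, with non-compactness replaced by \emph{essentiality}: no metric of the conformal class is invariant under $\Conf(M)$. Frances showed that this hypothesis is too weak. In Lorentzian signature it allows infinitely many topologies \cite{Fr1}, and for $p\ge2$ it does not even imply conformal flatness \cite{Fr3}. The Riemannian hypothesis has another reading, however. For $p=0$, the group $\Conf(M)$ is non-compact exactly when the derivatives of its elements can be arbitrarily small. This condition makes sense in all signatures.

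\begin{question}\label{q:main}
Suppose that a sequence of $\Conf(M)$ shrinks a nonempty open set to a point. Is $M$ a quotient of $\tEin^{p,q}$?
\end{question}

What is known here is local. The open set which is shrunk is locally conformally Ricci-flat, and it is conformally flat if $p\le 1$ \cite[Th.~1.2, 1.3]{Fr2}. For $p\ge2$ it need not be flat: see the contracting flow of Frances and Melnick \cite[\S6]{FM}. In any signature, these results say nothing about the rest of $M$. To extend flatness to the whole manifold, one has relied on analyticity, as in \cite{FM,DFMPZ}, or on a large group, such as a simple Lie group or a lattice of maximal rank \cite{BN,FZ,P1,P2}.

\subsection{Statement of results}

We answer Question \ref{q:main} affirmatively, under a pointwise hypothesis.

\begin{theorem}\label{t:main}
Let $(M,g)$ be a smooth, closed, connected pseudo-Riemannian manifold of signature $(p,q)$ and dimension $n\ge3$. Then:
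\begin{enumerate}
\item either there is $c>0$ such that $\|D_xf\|\ge c$ for all $f\in\Conf(M)$ and $x\in M$;
\item or $(M,g)$ is conformally flat, and its universal cover is conformally diffeomorphic to $\tEin^{p,q}$. If moreover $p\ge2$, then $M$ is $\Sph^p\times\Sph^q$ or a quotient of it by an involution.
\end{enumerate}
\end{theorem}

A sequence of conformal immersions which converges uniformly on compact sets converges in the $C^\infty$ topology \cite[Th.~1.2]{Fr2}. Hence (1) fails in the situation of Question \ref{q:main}. It also fails as soon as one conformal transformation has a periodic point where the derivative has spectral radius less than one. In particular, the non-flat contraction of \cite[\S6]{FM} is never the germ of a conformal transformation of a closed manifold. The theorem applies as well to the contracting sequences that Pecastaing finds in lattices of maximal rank \cite{P1}, including in the Lorentzian case left aside in \cite{P2}.

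The hypothesis is sharp. In every signature with $p\ge1$, the conclusion fails if the derivatives are only required to converge to a map of rank one (Section \ref{s:example}).

We next consider fixed points. The $2$-jet of $f\in\Conf(M)$ at a fixed point is described by its \emph{holonomy}, an element $h\in\OO(p+1,q+1)$ which preserves a null ray $\R_+o$. Say that $o$ is \emph{dominant} if, among the Jordan blocks of $h$ whose eigenvalue has maximal modulus, exactly one has maximal size, and the eigenline of this block is $\R o$. When this size is at least two, the fixed point is a non-linearizable one in the sense of \cite{FM}, and the derivative there need not be contracting.

\begin{theorem}\label{t:fixed}
If some $f\in\Conf(M)$ has a fixed point at which $o$ is dominant, then conclusion (2) of Theorem \ref{t:main} holds.
\end{theorem}

Let $X$ be a conformal vector field with a singularity $x_0$ at which the derivatives of the flow are bounded. Its holonomy flow is a commuting product $\kappa^t\tau^t$, with $\{\kappa^t\}$ relatively compact and $\{\tau^t\}$ a flow of translations of $\R^{p,q}$ \cite[\S4]{FM}. When $\{\tau^t\}$ is nontrivial, Frances and Melnick find a conformally flat open set with $x_0$ in its closure. They ask whether $M$ is flat everywhere if it is compact \cite[Question 1.5]{FM}.

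\begin{corollary}\label{c:FM}
If the translations $\tau^t$ are timelike or spacelike, then $(M,g)$ is conformally flat, and is a quotient of $\tEin^{p,q}$.
\end{corollary}

We do not settle the case of lightlike translations, where the flow collapses open sets onto curves. For the same reason, Theorem \ref{t:main} does not prove the Lorentzian Lichnerowicz conjecture (see \cite{DFMPZ}). It does dispose, for smooth metrics, of every case of that conjecture in which some derivatives tend to zero. Global results related to Corollary \ref{c:FM}, for c-projective, quaternionic and CR structures, are due to Erickson \cite{E}.

\subsection{Summary of the article}

Section \ref{s:background} recalls the tractor bundle and the development of paths. In Section \ref{s:contraction} we attach to a contracting sequence its \emph{basin} $E$. It carries a parallel null tractor, and therefore the Ricci-flat metric found in \cite{Fr2}.

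Section \ref{s:basin} is the core of the proof. Compactness of $M$ forces $E$ to have bounded intrinsic diameter. It follows that the curvature decays at the boundary of $E$. On the other hand, the holonomy of $E$ is unipotent, so a component of the curvature is constant along a family of null geodesics. These two facts are compatible only if $E$ is flat, and we then show that $E$ is a whole Minkowski space.

In Section \ref{s:global} we use the inverse sequence to cross the boundary of $E$. We find another basin on the other side, and conclude that $M$ is tiled by basins. Theorem \ref{t:fixed} is proved in Section \ref{s:fixed}.

For $p=0$, Theorem \ref{t:main} is the Ferrand--Obata theorem, so \emph{we assume $p\ge1$ from now on}.

\section{Geometric background}\label{s:background}

\subsection{The model space}

Let $\XX\cong\Sph^p\times\Sph^q$ be the space of null rays of $\R^{p+1,q+1}$, a double cover of $\Ein^{p,q}$. A null vector $V\ne0$ defines the \emph{Minkowski patch}
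\[
\PP_V=\{\R_+Z\in\XX \mid \la V,Z\ra>0\},
\]
which is conformal to $\R^{p,q}$. The patches $\PP_V$ and $\PP_{-V}$ are separated by the cone $\la V,\cdot\ra=0$. This cone is a smooth hypersurface away from the two rays $\R_+(\pm V)$.

\subsection{The tractor bundle}

We refer to \cite{BEG,CS} for the following facts. Write $Q(\xi)=g(\xi,\xi)$, and let $\Sch$ be the Schouten endomorphism of $g$. The tractor bundle $\TT=\R\oplus TM\oplus\R$ has a metric of signature $(p+1,q+1)$ and a metric connection:
\begin{align}
\la(\sigma,\mu,\rho),(\sigma',\mu',\rho')\ra&=\sigma\rho'+\rho\sigma'+g(\mu,\mu'),\notag\\
\nabla_w(\sigma,\mu,\rho)&=\big(w\sigma-g(w,\mu),\ \nabla_w\mu+\rho w+\sigma\Sch w,\ w\rho-g(\Sch w,\mu)\big).\label{e:conn}
\end{align}
The curvature $\Omega$ of this connection vanishes on an open set exactly when $g$ is conformally flat there. We put $o=(0,0,1)$, so that $\la(\sigma,\mu,\rho),o\ra=\sigma$. Parallel transport along a piecewise smooth path $c$ is denoted $\Pi_c$. The auxiliary metric gives a Euclidean norm on $\TT$, and $\|\Pi_c^{\pm1}\|$ is bounded in terms of the length of $c$.

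The tractor bundles of $g$ and $e^{2\varphi}g$ are identified, with their metrics and connections, by
\begin{equation}\label{e:change}
(\sigma,\mu,\rho)\mapsto\big(e^{\varphi}\sigma,\ e^{-\varphi}(\mu+\sigma\Upsilon),\ e^{-\varphi}(\rho-g(\Upsilon,\mu)-\tfrac12Q(\Upsilon)\sigma)\big),
\end{equation}
where $\Upsilon=\operatorname{grad}\varphi$. Let $f\in\Conf(M)$, with $f^*g=e^{2\varphi}g$. It induces isometries $A_f(x):\TT_x\to\TT_{f(x)}$ such that
\begin{equation}\label{e:equiv}
A_f(c(1))\,\Pi_c=\Pi_{f\circ c}\,A_f(c(0))
\end{equation}
for every path $c$. Introduce the null tractor $V_\Upsilon=(1,-\Upsilon,-\frac12Q(\Upsilon))$. By \eqref{e:change}, for $Z=(\sigma,\mu,\rho)$,
\begin{equation}\label{e:Af}
e^{\varphi}A_f\,Z=\big(e^{2\varphi}\sigma,\ Df(\mu+\sigma\Upsilon),\ \la V_\Upsilon,Z\ra\big).
\end{equation}
Note that $A_fo=e^{-\varphi}o$ and $e^\varphi\le C\|Df\|$. At a fixed point $x$, the holonomy of $f$ is $A_f(x)$.

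\subsection{Development and the exponential map}

Let $\XX_x$ be the space of null rays of $\TT_x$, seen inside the unit sphere. For a path $c$ starting at $x$, let $\Pi_t$ be the transport along $c|_{[0,t]}$, and put $c^\sharp(t)=\Pi_t^{-1}o\in\TT_x$. The curve $\R_+c^\sharp$ in $\XX_x$ is the \emph{development} of $c$. By \eqref{e:equiv}, the development of $f\circ c$ is the image by $A_f(x)$ of that of $c$.

\begin{lemma}\label{l:length}
If $\|\Pi_t^{\pm1}\|\le K$ for all $t$, the ratio between the lengths of $c$ and of its development is bounded above and below in terms of $K$. If the developments of paths $c_k$ have lengths tending to $0$, then so do the $c_k$.
\end{lemma}

\begin{proof}
The velocity of $c^\sharp$ is $\Pi_t^{-1}(0,c',0)$, and the speed of the development is $|c^\sharp\wedge (c^{\sharp})'|/|c^\sharp|^2$. This gives the first claim. For the second, apply it to initial subpaths of length at most $1$.
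\end{proof}

Fix a null vector $e_0\in\R^{p+1,q+1}$. The Cartan bundle $B$ is the bundle of isometries $\beta:\R^{p+1,q+1}\to\TT_x$ with $\beta e_0\in\R_+o$. The Cartan connection $\omega=\beta^{-1}\nabla\beta$ is a parallelism on $B$. If $\beta(t)$ is a path in $B$ over $c$, then
\begin{equation}\label{e:cartan}
\Pi_t^{-1}\beta(t)=\beta(0)h(t),\qquad\text{where } h^{-1}h'=\omega(\beta'),\ h(0)=1.
\end{equation}
Thus a path is determined by its development, and any smooth curve issued from $\R_+o$ is a development for a short time.

For $\Upsilon,\xi\in T_xM$, let $\hat\xi=(0,\xi,g(\Upsilon,\xi))$, which is orthogonal to $o$ and $V_\Upsilon$. The formula
\[
j_\Upsilon(\xi)=o+\hat\xi-\tfrac12Q(\xi)V_\Upsilon
\]
parametrizes the patch $\PP_{V_\Upsilon}\subset\XX_x$. Let $\exp_{x,\Upsilon}(\xi)$ be the endpoint of the path whose development is $s\mapsto \R_+j_\Upsilon(s\xi)$, $s\in[0,1]$, when this path exists. This is the exponential map of $\omega$, projected to $M$. It is smooth in $(x,\Upsilon,\xi)$, on an open domain. By compactness there is $r_0>0$ such that every $\exp_{x,0}$ is defined and injective on $\{|\xi|\le r_0\}$, the corresponding paths having length at most $1$. If $\Upsilon$ is the gradient at $x$ of the function $\varphi$ associated to $f$, then \eqref{e:Af} gives $e^\varphi A_f\,j_\Upsilon(\xi)=j_0(D_xf\,\xi)$. Hence
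\begin{equation}\label{e:exp}
f\circ\exp_{x,\Upsilon}=\exp_{f(x),0}\circ D_xf.
\end{equation}

\begin{lemma}\label{l:direction}
There is $\delta>0$ with the following property. For every $x\in M$ and every $V=(\sigma,\mu,\rho)\in\TT_x$ with $\sigma>0$, there is $\xi\in T_xM$ with $|\xi|\le r_0$ and
\[
\la V,j_0(s\xi)\ra\ge\delta\,(\sigma+s|\mu|+s^2|\rho|)\qquad\text{for all } s\in[0,1].
\]
\end{lemma}

\begin{proof}
The left side is $\sigma+s\,g(\mu,\xi)-\frac12s^2\rho\,Q(\xi)$. Since $g$ is indefinite and $M$ is compact, there is $\delta_0>0$ such that, for each $x$ and each sign $\varepsilon$, the space $T_xM$ has a basis $(\xi_i)$ with $|\xi_i|\le r_0$, $\varepsilon Q(\xi_i)\ge\delta_0$, and $\max_i|g(\mu,\xi_i)|\ge\delta_0|\mu|$ for all $\mu$. Choose $\varepsilon$ with $\varepsilon\rho\le0$, and take for $\xi$ one of the $\pm\xi_i$.
\end{proof}

\subsection{Null geodesics}\label{ss:null}

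Let $c$ be a null geodesic of $g$ with $c'(0)=w$. By \eqref{e:conn}, $c^\sharp$ solves
\begin{equation}\label{e:sturm}
u''+g(\Sch c',c')\,u=0.
\end{equation}
So $c^\sharp=a\,o+b\,(0,w,0)$, where $a,b$ are the scalar solutions with $(a,a')(0)=(1,0)$ and $(b,b')(0)=(0,1)$. The development turns monotonically around a great circle. We say that $c$ \emph{reaches its antipode} if $b$ has a positive zero. Equivalently, the development reaches the ray of $-o$, which is a conformally invariant property. If $V$ is parallel along $c$, then $\la V,o\ra$ also solves \eqref{e:sturm}.

We shall use two consequences of the compactness of $M$. A maximal geodesic ray has infinite length. And a sufficiently small ball contains no geodesic of infinite length, because geodesics parametrized by auxiliary arc length have bounded acceleration.

\section{Contracting sequences and their basins}\label{s:contraction}

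For a sequence $(f_k)$ of $\Conf(M)$, we write $A_k$, $\varphi_k$, $\Upsilon_k$ for the objects associated to $f_k$.

\begin{definition}
Let $x_k\to x$. The sequence $(f_k)$ \emph{contracts along $(x_k)$, with limit $(V,y)$}, if $f_k(x_k)\to y$ and there are numbers $a_k>0$ such that
\[
a_kA_k(x_k)\longrightarrow\la V,\cdot\ra\,o_y,\qquad\text{where } V\in\TT_x,\ \la V,o\ra>0.
\]
If $x_k=x$ for all $k$, we say that $(f_k)$ \emph{contracts at $x$}.
\end{definition}

Evaluating on $o$ shows that $a_ke^{-\varphi_k(x_k)}\to\la V,o\ra$. By \eqref{e:Af}, the definition therefore means that $f_k(x_k)$ converges, that $D_{x_k}f_k\to0$, and that $\Upsilon_k(x_k)$ has a limit $\Upsilon$. The tractor $V$ is a positive multiple of $V_\Upsilon$, hence is null.

\begin{lemma}\label{l:propagation}
Suppose that $(f_k)$ contracts along $(x_k)$ with limit $(V,y)$. Let $c_k$ be paths from $x_k$ converging, piecewise $C^1$, to a path $c$ such that $\la V,c^\sharp(t)\ra>0$ for all $t$. Then the length of $f_k\circ c_k$ tends to $0$. Moreover $(f_k)$ contracts along $(c_k(1))$ with limit $(\Pi_cV,y)$, and with the same numbers $a_k$.
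\end{lemma}

\begin{proof}
The curves $a_kA_k(x_k)c_k^\sharp$ converge, piecewise $C^1$, to $\la V,c^\sharp\ra\,o_y$. This limit stays on one ray and does not vanish. So the developments of the $f_k\circ c_k$ have lengths tending to $0$. Apply Lemma \ref{l:length}, and then \eqref{e:equiv}.
\end{proof}

Taking $c$ constant, we see that contraction along one sequence tending to $x$ implies contraction along all of them, and in particular at $x$.

\begin{proposition}\label{p:start}
If $\|D_{x_k}f_k\|\to0$, then a subsequence of $(f_k)$ contracts at some point.
\end{proposition}

\begin{proof}
Write $D_k=D_{x_k}f_k$, evaluate $\varphi_k$ and $\Upsilon_k$ at $x_k$, and put $V_k=V_{\Upsilon_k}$. Let $\xi_k$ be given by Lemma \ref{l:direction} for $V_k$, and let $c_k(s)=\exp_{x_k,0}(s\xi_k)$. By \eqref{e:Af}, the development of $f_k\circ c_k$ is the ray of
\[
\big(-\tfrac12e^{2\varphi_k}s^2Q(\xi_k),\ \ D_k(s\xi_k-\tfrac12s^2Q(\xi_k)\Upsilon_k),\ \ m_k(s)\big),
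\]
where $m_k(s)=\la V_k,j_0(s\xi_k)\ra\ge\delta(1+s|\Upsilon_k|)$. After division by $m_k(s)$, the first two components are $O(\|D_k\|)$, uniformly in $s$. Their coordinates are rational functions of $s$ of degree at most two, so have at most three intervals of monotonicity. Thus the development has length $O(\|D_k\|)$, and the length of $f_k\circ c_k$ tends to $0$.

Pass to a subsequence such that $x_k$ and $\xi_k$ converge, $f_k(x_k)\to y$, and $V_k/|V_k|\to V$. Then $c_k$ converges to a path $c$. Again by \eqref{e:Af},
\[
\|e^{\varphi_k}A_k(x_k)-\la V_k,\cdot\ra\,o\|\le C\|D_k\|(1+|\Upsilon_k|)=o(|V_k|).
\]
So \eqref{e:equiv} gives $|V_k|^{-1}e^{\varphi_k}A_k(c_k(1))\to\la\Pi_cV,\cdot\ra\,o_y$. Lemma \ref{l:direction} shows that $m_k(1)/|V_k|$ is bounded below, whence $\la\Pi_cV,o\ra>0$.
\end{proof}

Suppose now that $(f_k)$ contracts at $x_0$ with limit $(V,y)$. We normalize by $a_k=e^{\varphi_k(x_0)}$, so that $V=V_\Upsilon$ with $\Upsilon=\lim\Upsilon_k(x_0)$.

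\begin{definition}
The \emph{basin} $E$ is the set of endpoints of the paths $c$ from $x_0$ such that $\la V,c^\sharp(t)\ra>0$ for all $t$.
\end{definition}

The set $E$ is open and connected. By Lemma \ref{l:propagation}, $\Pi_cV$ is determined by the limit of $a_kA_k(c(1))$, so it depends only on $c(1)$. Thus $V$ extends to a parallel null section $V=(\sigma,\mu,\rho)$ over $E$, with $\sigma>0$. We record three properties. The first is the definition, and the others follow from Lemma \ref{l:propagation}.
\begin{itemize}
\item[(B1)] A path which starts in $E$, and along which the transport of $V$ keeps $\la V,o\ra>0$, stays in $E$.
\item[(B2)] The sequence contracts at each point of $E$, and $f_k\to y$ uniformly on compact subsets of $E$.
\item[(B3)] For every path $c$ in $E$, the length of $f_k\circ c$ tends to $0$.
\end{itemize}

\section{The basin is a Minkowski space}\label{s:basin}

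We keep these notations and equip $E$ with the metric $g_0=\sigma^{-2}g$. The aim of this section is the following.

\begin{theorem}\label{t:basin}
The manifold $(E,g_0)$ is isometric to $\R^{p,q}$. Every path in $\PP_V\subset\XX_{x_0}$ starting at $\R_+o$ is the development of a path in $E$. There is a constant $K$ such that $\|\Pi_c\|\le K$ for all paths $c$ in $E$.
\end{theorem}

\subsection{The basin has bounded diameter}

\begin{proposition}\label{p:fat}
There is $L$ such that every point of $E$ is joined to $x_0$ by a path in $E$ of length at most $L$. The section $V$ is bounded on $E$. For each $\varepsilon>0$, the set $\{z\in E\mid\sigma(z)\ge\varepsilon\}$ is compact.
\end{proposition}

\begin{proof}
Along a path of length $\ell\le1$ from $z\in E$, the function $\la V,o\ra$ varies by at most $C\ell\,|V(z)|$. By (B1), there is $r>0$ such that
\begin{equation}\label{e:ball}
B\big(z,\ r\,\sigma(z)/|V(z)|\big)\subset E\qquad\text{for all } z\in E.
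\end{equation}
Apply Lemma \ref{l:direction} to $V(z)$. By (B1), the path $\exp_{z,0}(s\xi)$ lies in $E$. It has length at most $1$, and it ends in the set
\[
E_1=\{z'\in E\mid \sigma(z')\ge\delta_1|V(z')|\},
\]
where $\delta_1>0$ does not depend on $z$. The balls of radius $r\delta_1$ centered on $E_1$ are contained in $E$. As $M$ is compact, finitely many of them cover $E_1$. Joining their centers to $x_0$ inside $E$ gives the bound $L$. It follows that $V$ is bounded. Then \eqref{e:ball} shows that $\{\sigma\ge\varepsilon\}$ is closed in $M$.
\end{proof}

We call \emph{short} the paths in $E$ which start at $x_0$ and have length at most $L+1$. Transport along short paths is uniformly bounded.

\subsection{Vanishing of the curvature}

Since $V$ is parallel, $\mu=\operatorname{grad}\sigma$. By \eqref{e:change}, $V$ becomes $(1,0,0)$ in the splitting defined by $g_0$. Then \eqref{e:conn} shows that the Schouten tensor of $g_0$ vanishes, and that the connection induced on $V^\perp/\R V\cong TE$ is the Levi-Civita connection of $g_0$. In the splitting of $g$, this isometry onto $(TE,g_0)$ is
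\begin{equation}\label{e:frame}
F=(\tau,\nu,*)\in V^\perp\ \longmapsto\ \sigma\nu-\tau\mu .
\end{equation}
Let $H$ be the full holonomy group of $g_0$ at $x_0$, and $R$ its curvature tensor.

\begin{lemma}\label{l:unipotent}
Every element of $H$ is unipotent.
\end{lemma}

\begin{proof}
Let $c$ be a loop in $E$ at $x_0$. By \eqref{e:equiv}, $\Pi_c$ is conjugate to $\Pi_{f_k\circ c}$, which tends to the identity by (B3). So all the eigenvalues of $\Pi_c$ equal $1$.
\end{proof}

Holonomy is controlled by shrinking loops in a similar way in \cite{E}. By Kolchin's theorem, $H$ is unitriangular in some basis $(\epsilon_1,\dots,\epsilon_n)$ of $T_{x_0}E$:
\[
h\epsilon_i-\epsilon_i\in\operatorname{span}(\epsilon_1,\dots,\epsilon_{i-1})\qquad\text{for all } h\in H .
\]
The same theorem gives a nonzero fixed vector in every nonzero subquotient of a tensor representation of $H$, and in its dual.

The next estimate is a weak form of the peeling property of asymptotically flat spaces. It needs no regularity of $\partial E$.

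\begin{lemma}\label{l:decay}
Let $(e_i)$ be the frame at $z\in E$ obtained by $g_0$-parallel transport of $(\epsilon_i)$ along a short path. Then
\[
|e_i\sigma|\le C\sigma(z),\qquad |g_0(R(e_i,e_j)e_l,e_m)|\le C\sigma(z),
\]
with $C$ independent of $z$ and of the path.
\end{lemma}

\begin{proof}
Lift the $\epsilon_i$ to $V^\perp$ and transport the lifts along the path. We get bounded tractors $F_i=(\tau_i,\nu_i,*)$, and $e_i=\sigma\nu_i-\tau_i\mu$ by \eqref{e:frame}. Since $V$ is null, $Q(\mu)=-2\sigma\rho$. Therefore
\begin{align*}
e_i\sigma&=g(\mu,e_i)=\sigma\,\big(g(\mu,\nu_i)+2\tau_i\rho\big),\\
e_i\wedge e_j&=\sigma\,\big(\sigma\,\nu_i\wedge\nu_j-\tau_j\,\nu_i\wedge\mu-\tau_i\,\mu\wedge\nu_j\big).
\end{align*}
Both are $O(\sigma)$, because $V$ is bounded. Finally,
\[
g_0(R(e_i,e_j)e_l,e_m)=\la\Omega(e_i,e_j)F_l,F_m\ra,
\]
and $\Omega$ is a bounded $2$-form on the compact manifold $M$.
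\end{proof}

\begin{proposition}\label{p:flat}
The metric $g_0$ is flat.
\end{proposition}

\begin{proof}
Suppose that $R\ne0$, so that $H\neq\{1\}$. The vectors $hv-v$, for $h\in H$ and $v\in T_{x_0}E$, span a nonzero invariant subspace. It contains a nonzero $H$-fixed vector. Fixed vectors are orthogonal to all the $hv-v$, so this one is null. It extends to a parallel null vector field $Y$ on $(E,g_0)$. This is a Killing field with $\nabla Y=0$, hence $\nabla_YR=\mathcal L_YR=0$.

Transport the tensors $R_z$, $z\in E$, back to $x_0$ along all paths in $E$. The results span a nonzero $H$-invariant space $\mathcal S$. Choose a nonzero $H$-invariant linear form on $\mathcal S$, and let $\Phi(z)$ be its value on a transport of $R_z$. By invariance, this does not depend on the path. The function $\Phi$ is smooth, is not identically zero, and is constant along the orbits of $Y$. Computing it with short paths, we get from Lemma \ref{l:decay}
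\[
|\Phi|\le C\sigma .
\]
By Proposition \ref{p:fat}, for small $\varepsilon>0$ the set $\Lambda=\{|\Phi|\ge\varepsilon\}$ is a nonempty compact subset of $E$. It is invariant under $Y$, so it contains an orbit of $Y$ of infinite length. This orbit is a null geodesic of $g_0$. Its image by $f_k$ is then, up to parametrization, a null geodesic of $g$ of infinite length contained in $f_k(\Lambda)$. But $f_k(\Lambda)$ shrinks to $y$ by (B2). This contradicts Section \ref{ss:null}.
\end{proof}

\subsection{Completeness and simple connectedness}

The next argument adapts the one of Fried, Goldman and Hirsch \cite{FGH} for compact affine manifolds with unipotent holonomy.

\begin{proposition}\label{p:complete}
The metric $g_0$ is geodesically complete.
\end{proposition}

\begin{proof}
Cover $E$ by small balls. On each of them, choose a parallel frame $(e_i^\alpha)$ obtained from $(\epsilon_i)$ by transport along short paths. With a subordinate partition of unity, put $w_i=\sum_\alpha\chi_\alpha e_i^\alpha$. Lemma \ref{l:decay} gives $|w_i\log\sigma|\le C$. So the $w_i$ are complete vector fields on $E$, by Proposition \ref{p:fat}.

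Let $u=(u_1,\dots,u_n):\tilde E\to\R^n$ be the affine developing map of the universal cover, written in the basis $(\epsilon_i)$, with $u(\tilde x_0)=0$. Since $H$ is unitriangular, the lifts of the $w_i$ satisfy $w_iu_i=1$, and $w_iu_j=0$ for $j>i$. Let $\phi_i^t$ be their flows, and put
\[
\Psi(t_1,\dots,t_n)=\phi_1^{t_1}\circ\dots\circ\phi_n^{t_n}(\tilde x_0).
\]
Then $u_j\circ\Psi-t_j$ depends only on $t_{j+1},\dots,t_n$. Hence $u\circ\Psi$ is a diffeomorphism of $\R^n$, and the local diffeomorphism $u$ has a section defined on all of $\R^n$. The image of this section is open and closed in $\tilde E$. So $u$ is a diffeomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:basin}]
By \eqref{e:conn}, written for $g_0$, the $g_0$-geodesic from $x_0$ with velocity $\xi$ has development $\R_+j_\Upsilon(s\xi)$. Thus $\exp_{x_0,\Upsilon}$ is the exponential map of $g_0$. By Propositions \ref{p:flat} and \ref{p:complete}, it is a covering $T_{x_0}M\to E$.

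If this covering is not trivial, then $\exp_{x_0,\Upsilon}(v)=x_0$ for some $v\neq0$. Write $\Upsilon_k=\Upsilon_k(x_0)$ and $D_k=D_{x_0}f_k$. The maps $\exp_{x_0,\Upsilon_k}$ converge smoothly near $v$ to the local diffeomorphism $\exp_{x_0,\Upsilon}$. So there are $v_k\to v$ with $\exp_{x_0,\Upsilon_k}(v_k)=x_0$. By \eqref{e:exp},
\[
\exp_{f_k(x_0),0}(D_kv_k)=f_k(x_0).
\]
The vectors $D_kv_k$ are nonzero and tend to $0$, which contradicts the definition of $r_0$.

So $E$ is isometric to $\R^{p,q}$, and the tractor connection on $E$ has trivial holonomy. Development defines a map $E\to\PP_V$, sending $\exp_{x_0,\Upsilon}(\xi)$ to $\R_+j_\Upsilon(\xi)$, which is a diffeomorphism. Finally, transport between two points of $E$ can be computed with two short paths, so it is uniformly bounded.
\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:global}

We keep a contracting sequence $(f_k)$, with basin $E$ and limit $(V,y)$. Let a null geodesic leave $E$. We shall see that its images by the $f_k$ start near $y$ and develop onto almost a half circle. To use this, we must know that these images have bounded length, that is, that they do not spiral in $M$. This information comes from the inverse sequence.

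\subsection{The inverse sequence}

\begin{lemma}\label{l:inverse}
Let $\zeta\in T_yM$ satisfy $Q(\zeta)>0$ and $|\zeta|<r_0$, and let $c_\zeta(s)=\exp_{y,0}(s\zeta)$. A subsequence of $(f_k^{-1})$ has a basin $E'$ containing $c_\zeta((0,1])$. Its parallel tractor is a positive multiple of the transport of $-o_y$ along $c_\zeta$.
\end{lemma}

\begin{proof}
Let $y_k=f_k(x_0)$, and choose $\zeta_k\in T_{y_k}M$ tending to $\zeta$. Put $c_k'(s)=\exp_{y_k,0}(s\zeta_k)$ and $c_k=f_k^{-1}\circ c_k'$. The development of $c_k$ is $\R_+j_{\Upsilon_k}(s\xi_k)$, where $\xi_k=D_k^{-1}\zeta_k$. We can write $j_{\Upsilon_k}=b_k\circ j_\Upsilon$, where the $b_k$ are isometries of $\TT_{x_0}$ which fix $o$ and tend to the identity.

\emph{The $c_k$ have bounded length.} The curves $\gamma_k(s)=\R_+j_\Upsilon(s\xi_k)$ lie in $\PP_V$. They are polynomial of degree at most two, so their lengths are bounded, by Crofton's formula. Fix $\beta_0\in B$ above $x_0$. A maximal compact subgroup of $\OO(p+1,q+1)$ is transitive on $\XX$. We can thus write $\gamma_k=\R_+\beta_0h_ke_0$, where the $h_k$ are paths of bounded length in this subgroup, starting at $1$. Consider the equation
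\[
\omega(\beta')=h_k^{-1}h_k'
\]
on $B$. Its right side is bounded in $L^1$. By \eqref{e:cartan} and Theorem \ref{t:basin}, the solution starting at $\beta_0$ is $\Pi_s\beta_0h_k(s)$, above a path in $E$. It stays in a compact subset of $B$ which is independent of $k$. By Gronwall's lemma, for large $k$, the solution starting at $b_k\beta_0$ exists on $[0,1]$ and stays in a slightly larger compact set. Its projection to $M$ has bounded length, and has development $b_k\gamma_k$. This projection is $c_k$, which proves the claim.

We may therefore assume that $c_k(1)\to z$ and $\Pi_{c_k}\to\Pi_\infty$. The inverse of $D_k$ is $e^{-2\varphi_k(x_0)}$ times its $g$-adjoint. Hence
\[
Q(\xi_k)=e^{-2\varphi_k(x_0)}Q(\zeta_k)\to+\infty,\qquad |\xi_k|/Q(\xi_k)=O(\|D_k\|)\to0 .
\]
So $b_k\gamma_k(1)$ tends to the ray of $-V$. This means that $\Pi_\infty V=-\lambda\,o_z$ with $\lambda>0$.

Now $A_{f_k^{-1}}(y_k)$ is the adjoint of $A_k(x_0)$, so $a_kA_{f_k^{-1}}(y_k)\to\la o_y,\cdot\ra V$. By \eqref{e:equiv},
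\[
a_kA_{f_k^{-1}}(c_k'(1))\longrightarrow\la-\lambda\,\Pi_{c_\zeta}o_y,\cdot\ra\,o_z .
\]
Since $\la-o_y,j_0(s\zeta)\ra=\frac12s^2Q(\zeta)$ is positive for $s>0$, the sequence $(f_k^{-1})$ contracts at $c_\zeta(1)$. By (B1), its basin contains $c_\zeta((0,1])$.
\end{proof}

\begin{proposition}\label{p:antipode}
Every null geodesic issued from $y$ reaches its antipode.
\end{proposition}

\begin{proof}
Let $c$ be the maximal null geodesic ray with initial velocity $w\in T_yM$. Choose $\zeta$ as in Lemma \ref{l:inverse} with $g(\zeta,w)>0$, and let $E'$ be the corresponding basin. A null geodesic segment in $E'$ develops injectively into a half circle. By Theorem \ref{t:basin} and Lemma \ref{l:length}, such segments have length at most some constant $L'$.

Suppose that $c$ does not reach its antipode, so that $b(t)>0$ for $t>0$. Choose $t_1$ such that $c|_{[0,t_1]}$ has length greater than $L'$. Let $w_s$ be the $g$-parallel transport of $w$ to $c_\zeta(s)$. Let $c_s$ be the null geodesic with initial velocity $w_s$, and $a_s,b_s$ the associated solutions of \eqref{e:sturm}. Write $(\sigma_s,\mu_s,\rho_s)$ for the transport of $-o_y$ to $c_\zeta(s)$. By \eqref{e:conn},
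\[
0<\sigma_s=O(s^2),\qquad g(\mu_s,w_s)=s\,g(\zeta,w)+O(s^2).
\]
Along $c_s$, the product of this parallel tractor with $o$ is
\[
\sigma_s\,a_s(t)+g(\mu_s,w_s)\,b_s(t).
\]
For small $s$, this is positive on a fixed interval $[0,\varepsilon]$, where $a_s>0$ and $b_s\ge0$. It is positive on $[\varepsilon,t_1]$ too, since after division by $s$ it converges uniformly to $g(\zeta,w)\,b(t)$. By (B1), $c_s([0,t_1])\subset E'$, so this segment has length at most $L'$. Letting $s\to0$ gives a contradiction.
\end{proof}

\subsection{Crossing the boundary of a basin}

\begin{proposition}\label{p:cross}
Let $c$ be a null geodesic starting in $E$, and let $V(t)$ be the transport of $V$ along it. Suppose that $\sigma(t)=\la V(t),o\ra$ has a first zero $t_1$. For $t_2>t_1$ close to $t_1$, a subsequence of $(f_k)$ contracts at $c(t_2)$. The limit tractor is a positive multiple of $-V(t_2)$.
\end{proposition}

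\begin{proof}
As a nonzero solution of \eqref{e:sturm}, $\sigma$ changes sign at $t_1$. Choose $t_0<t_1<t_2$ so close to each other that $\sigma(t_2)<0$ and that the segment $\bar c=c|_{[t_0,t_2]}$ does not reach its antipode. Note that $c(t_0)\in E$ by (B1).

The null geodesic segments $f_k\circ\bar c$ do not reach their antipodes either. Their initial points tend to $y$, and we may assume that their initial directions converge. By Proposition \ref{p:antipode}, the geodesic from $y$ in the limit direction reaches its antipode after some length $\ell$. The function $b$ changes sign there, so nearby null geodesics reach theirs within length $\ell+1$. Thus $f_k\circ\bar c$ has length at most $\ell+1$ for large $k$.

We may now assume that $f_k(c(t_2))\to y'$ and $\Pi_{f_k\circ\bar c}\to\Pi_\infty$. The development of $f_k\circ\bar c$ ends at the ray of
\[
a_kA_k(c(t_0))\,\bar c^{\,\sharp}(t_2)\longrightarrow\sigma(t_2)\,o_y .
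\]
Hence $\Pi_\infty o_y=-\lambda\,o_{y'}$ with $\lambda>0$. By \eqref{e:equiv},
\[
a_kA_k(c(t_2))\longrightarrow\la V(t_2),\cdot\ra\,\Pi_\infty o_y=\la-\lambda V(t_2),\cdot\ra\,o_{y'} .
\]
Since $\la-V(t_2),o\ra>0$, this is the desired contraction.
\end{proof}

\subsection{End of the proof}

Suppose that alternative (1) of Theorem \ref{t:main} fails. By Proposition \ref{p:start}, there is a contracting sequence, with a basin $E$ and a parallel tractor $V$.

\emph{Flatness.} Let $\mathcal U$ be the union of the basins of all contracting sequences. It is open, nonempty, and conformally flat by Theorem \ref{t:basin}. Consider a null geodesic segment starting in a basin. The corresponding function $\sigma(t)$ has finitely many zeros. Using (B1) and Proposition \ref{p:cross} in turn, we see that the segment lies in $\mathcal U$ away from these zeros. By continuity, every null geodesic which meets $\overline{\mathcal U}$ is contained in $\overline{\mathcal U}$. Null vectors span each tangent space, so any two points of $M$ are joined by a broken null geodesic. Therefore $\overline{\mathcal U}=M$, and $\Omega$ vanishes identically.

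\emph{The tiling.} On the universal cover $\tilde M$, development from a lift $\tilde x_0$ of $x_0$ is a conformal local diffeomorphism to $\XX_{x_0}$. It lifts to a map $\mathcal D:\tilde M\to\tEin^{p,q}$. The tractor $V$ extends to a parallel section over $\tilde M$, and we put $\tilde\sigma=\la V,o\ra$.

Call a component of $\{\tilde\sigma\ne0\}$ a \emph{tile} if it projects diffeomorphically onto a basin whose parallel tractor is a multiple of $V$. Basins are simply connected and satisfy (B1). So a component is a tile as soon as some sequence contracts at the projection of one of its points, with limit tractor a multiple of $V$. In particular the component of $\tilde x_0$ is a tile.

Outside a discrete set, $\{\tilde\sigma=0\}$ is a smooth hypersurface. Each of its smooth points is crossed transversally by a null geodesic. If one side is a tile, so is the other, by Proposition \ref{p:cross}. The complement of a discrete set in $\tilde M$ is connected, so all components are tiles.

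\emph{Completeness.} The unit sphere of $\TT_{x_0}$ induces an analytic Riemannian metric on $\XX_{x_0}$. Pull it back to $\tEin^{p,q}$ and to $\tilde M$. Let $\gamma$ be a geodesic of this metric in $\tilde M$, starting at $\tilde x_0$ and defined on a bounded interval $[0,t_*)$. Its development is an analytic curve which extends past $t_*$. The product of $V$ with this curve is analytic and nonzero at $t=0$. So $\tilde\sigma\circ\gamma$ has finitely many zeros, and $\gamma$ eventually stays in one tile.

Transport in that tile is bounded, by Theorem \ref{t:basin}. By Lemma \ref{l:length}, $\gamma$ has finite length for the lift of the auxiliary metric, which is complete. Hence $\gamma(t)$ converges as $t\to t_*$, and $\gamma$ extends. By the Hopf--Rinow theorem, the pulled-back metric is complete. So $\mathcal D$ is a covering, and thus a conformal diffeomorphism onto $\tEin^{p,q}$.

If $p\ge2$, then $\tilde M=\XX_{x_0}$ is compact and has two tiles, $\PP_V$ and $\PP_{-V}$. Their union has full measure, and each projects injectively to $M$. So the covering $\tilde M\to M$ has degree at most two. \qed

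\section{Fixed points: proof of Theorem \ref{t:fixed}}\label{s:fixed}

Let $x_0$ be the fixed point and $h=A_f(x_0)$. Write $ho=\lambda o$ with $\lambda>0$, and let $m$ be the size of the dominant block. Take the Jordan decomposition $h=h_se^N$, and let $W$ be the $\lambda$-eigenspace of $h_s$. By hypothesis, $N^{m-1}W=\R o$, and the maps $\lambda^{-k}k^{1-m}h^k$ converge to a map with image $\R o$. We write this limit as $\la V,\cdot\ra\,o$.

The centralizer of $h_s$ in the orthogonal group is reductive. By the Jacobson--Morozov theorem, $N$ belongs to an $\mathfrak{sl}_2$-triple which commutes with $h_s$. Let $N^-$ be its other nilpotent element, with $N^-=0$ if $N=0$. Then $o$ is a highest weight vector of weight $m-1$. The curve $\gamma(s)=e^{sN^-}o$ lies in $W$ and in the null cone. Multiplying matrices in $\mathrm{SL}_2(\R)$ gives, for $s\geq 0$,
\begin{equation}\label{e:sl2}
h^k\gamma(s)=\lambda^k(1+ks)^{m-1}\,\gamma\Big(\frac{s}{1+ks}\Big).
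\end{equation}
For small $s_0>0$, the curve $\R_+\gamma|_{[0,s_0]}$ is the development of a path $c$. By \eqref{e:sl2} and Lemma \ref{l:length}, the length of $f^k\circ c$ tends to $0$. Formula \eqref{e:sl2} also shows that $\la V,\gamma(s_0)\ra=s_0^{m-1}>0$. By \eqref{e:equiv},
\[
\lambda^{-k}k^{1-m}A_{f^k}(c(s_0))\longrightarrow\la\Pi_cV,\cdot\ra\,o_{x_0},\qquad \la\Pi_cV,o\ra>0 .
\]
So $(f^k)$ contracts at $c(s_0)$. In particular $D_{c(s_0)}f^k\to0$, and Theorem \ref{t:main} applies. \qed

\begin{proof}[Proof of Corollary \ref{c:FM}]
The holonomy of the time-one map of $X$ is $\kappa^1\tau^1$. Its semisimple part $\kappa^1$ has eigenvalues of modulus one. Its unipotent part $\tau^1$ is a translation by a non-null vector. As an element of $\OO(p+1,q+1)$, such a translation has one Jordan block of size three, with eigenline $\R o$, and its other blocks have size one. Thus $o$ is dominant.
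\end{proof}

\section{A flow collapsing an open set onto a curve}\label{s:example}

We finish by checking that Theorem \ref{t:main} is sharp. For $p\ge2$ we use the examples of Frances \cite{Fr3}. On $\R^n\setminus\{0\}$, consider
\[
g=2\,dx_1dx_2+2\,dx_3dx_4+x_3^2\,dx_1^2+\sum_{i\ge5}\pm\,dx_i^2 ,
\]
with signs chosen to give signature $(p,q)$. Up to symmetries, the only nonzero component of the curvature is $R_{1313}$. Since $dx_3$ is null, $g$ is Ricci-flat. Its Weyl tensor therefore vanishes nowhere. The linear maps
\[
\gamma=\diag\big(\tfrac12,\tfrac18,\tfrac12,\tfrac18,\tfrac14,\dots,\tfrac14\big),\qquad
\psi^t=\diag\big(1,e^{-2t},e^{-t},\dots,e^{-t}\big)
\]
are commuting homotheties of $g$. So $\{\psi^t\}$ descends to a conformal flow on the closed manifold $M=(\R^n\setminus\{0\})/\la\gamma\ra$, which is not conformally flat. On the image of $\{x_1\ne0\}$, as $t\to+\infty$, the maps $\psi^t$ converge with their derivatives to the projection onto the image of the $x_1$-axis. All the singular values of $D\psi^t$ but one tend to zero there.

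For $p=1$, take $g=2\,dx_1dx_2+\sum_{i\ge3}dx_i^2$, the same flow, and $\gamma=\frac12\,\mathrm{Id}$. The flow behaves in the same way on the quotient. This quotient is not covered by $\tEin^{1,n-1}$, since its developing map has image contained in one Minkowski patch.

\begin{thebibliography}{DFMPZ}

\bibitem[BN]{BN} U. Bader, A. Nevo: Conformal actions of simple Lie groups on compact pseudo-Riemannian manifolds, J. Differential Geom. 60 (2002), 355--387.

\bibitem[BEG]{BEG} T. N. Bailey, M. G. Eastwood, A. R. Gover: Thomas's structure bundle for conformal, projective and related structures, Rocky Mountain J. Math. 24 (1994), 1191--1217.

\bibitem[\v CS]{CS} A. \v Cap, J. Slov\'ak: Parabolic geometries I. Math. Surveys Monogr. 154, Amer. Math. Soc., 2009.

\bibitem[DG]{DG} G. D'Ambra, M. Gromov: Lectures on transformation groups: geometry and dynamics, Surveys in Differential Geometry 1 (1991), 19--111.

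\bibitem[DFMPZ]{DFMPZ} S. Dumitrescu, C. Frances, K. Melnick, V. Pecastaing, A. Zeghib: A local Lorentzian Ferrand--Obata theorem for conformal vector fields, arXiv:2511.03713.

\bibitem[E]{E} J. W. Erickson: Holonomy of parabolic geometries near isolated higher-order fixed points, arXiv:2406.05497.

\bibitem[Fe]{Fe} J. Lelong-Ferrand: Transformations conformes et quasi-conformes des vari\'et\'es riemanniennes compactes, Acad. Roy. Belg. Cl. Sci. M\'em. 39 (1971), no. 5.

\bibitem[Fr1]{Fr1} C. Frances: Sur les vari\'et\'es lorentziennes dont le groupe conforme est essentiel, Math. Ann. 332 (2005), 103--119.

\bibitem[Fr2]{Fr2} C. Frances: D\'eg\'enerescence locale des transformations conformes pseudo-riemanniennes, Ann. Inst. Fourier 62 (2012), 1627--1669; arXiv:1008.2436.

\bibitem[Fr3]{Fr3} C. Frances: About pseudo-Riemannian Lichnerowicz conjecture, Transform. Groups 20 (2015), 1015--1022.

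\bibitem[FM]{FM} C. Frances, K. Melnick: Formes normales pour les champs conformes pseudo-riemanniens, Bull. Soc. Math. France 141 (2013), 377--421; arXiv:1008.3781.

\bibitem[FZ]{FZ} C. Frances, A. Zeghib: Some remarks on conformal pseudo-Riemannian actions of simple Lie groups, Math. Res. Lett. 12 (2005), 49--56.

\bibitem[FGH]{FGH} D. Fried, W. Goldman, M. W. Hirsch: Affine manifolds with nilpotent holonomy, Comment. Math. Helv. 56 (1981), 487--523.

\bibitem[O]{O} M. Obata: The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971), 247--258.

\bibitem[P1]{P1} V. Pecastaing: Conformal actions of higher-rank lattices on pseudo-Riemannian manifolds, Geom. Funct. Anal. 30 (2020), 955--987.

\bibitem[P2]{P2} V. Pecastaing: Projective and conformal closed manifolds with a higher-rank lattice action, arXiv:1910.06199.

\end{thebibliography}

\end{document}
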